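# Gaussian samples and Wigner noise are equivalent once n ≫ d, with tight planted-clique hardness for sparse PCA

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $n$ samples from $\mathcal N(0,\Omega^{-1})$ in $\mathbb R^d$, and one observation of $\sqrt n\,\Omega$ in GOE noise, can be converted into each other in polynomial time once $n\ge Cd$. The total variation error is exponentially small. The loss in sample size is a constant factor for well-conditioned $\Omega$, and a factor $1+o(1)$ when $n\gg d$ and $\|\Omega-I\|\to0$. It follows that the spiked covariance and spiked Wigner models are computationally equivalent throughout their hard region for all $n\ge d$, whatever the structure of the spike. We also complete the planted-clique phase diagram of sparse PCA for $n\ge d$, for spikes of either sign. Each reduction draws one sample from an explicit log-concave density.

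## 1. Introduction

Let $W$ be a $d\times d$ GOE matrix, with variance 1 off the diagonal and 2 on it. Let $v\in\mathbb R^d$ be a unit vector, or $v=0$ under the null hypothesis. The two basic models of principal component analysis are

$$\mathsf{SpCov}(n,\theta,v)=\mathcal N(0,I+\theta vv^\top)^{\otimes n},\qquad \mathsf{SpWig}(\lambda,v)=\text{law of }\lambda vv^\top+W .$$

Shen, Shen and Marron [1] drew the phase diagram of sparse PCA for fixed $n$, in terms of a spike exponent and a sparsity exponent. When $n$ grows, a gap opens between what is statistically possible and what efficient methods achieve. Take $k$-sparse $v$ and $n\ge d$, and ignore logarithms. Detection and recovery are possible once $\theta\gg\sqrt{k/n}$, but the known polynomial-time methods need

$$\theta\gg \min(k,\sqrt d)/\sqrt n. \tag{1}$$

The spiked Wigner model has the same thresholds under $\lambda=\theta\sqrt n$; see [2] for references. Two central questions are whether (1) is the true limit of efficient algorithms, and whether the two models are the same problem.

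A *reduction with error $\varepsilon$* is a randomized algorithm that does not know the parameter and, for every parameter value, maps a sample of one model to within total variation distance $\varepsilon$ of the other. It must run in time polynomial in $n$, $d$ and the norm of its input. As is customary, we use real arithmetic.

### Best previous results

**Hardness.** Berthet and Rigollet [3] first reduced planted clique to a version of sparse PCA. The Gaussian model was treated by Gao, Ma and Zhou [4], Brennan, Bresler and Huleihel [5], and Brennan and Bresler [6]. For $n=d^\gamma$ with $\gamma\ge1$, these works give the full phase diagram when $\gamma=1$ or $\gamma\ge3$. For $1<\gamma<3$, the region $k>n^{1/6}$ is recorded as open in [2, Figure 1(b)]. For negative spikes, Brennan and Bresler [7] proved hardness when $k=o(n^{1/6})$, assuming a bipartite variant of the planted clique conjecture.

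**Equivalence.** Normalized Wishart matrices are close to GOE in total variation when $n\gg d^3$, and asymptotically singular to it when $n\ll d^3$ [8, 9]. Bresler and Harbuzova [2] gave the first reductions from $\mathsf{SpCov}$ to $\mathsf{SpWig}$. They proposed proving equivalence under $\lambda=\theta\sqrt n$ on every slice $\gamma\ge1$, and established equivalence for sparse spikes on part of the parameter range, up to factors $d^{o(1)}$. The equivalence is described as widely conjectured in [10]. Montanari and Wu [11] showed that the two models have the same asymptotic mutual information for fixed i.i.d. priors when $n\gg d$.

### New results

Our main theorem assumes neither sparsity nor low rank. For $\Omega\succ0$ define

$$\mathsf{Cov}_n(\Omega)=\mathcal N(0,\Omega^{-1})^{\otimes n},\qquad \mathsf{Wig}_s(\Omega)=\text{law of }\sqrt s\,\Omega+W .$$

**Theorem 1.** For every $\eta\in(0,1)$ there are $C,c>0$ such that, for all $d\ge1$ and $n\ge Cd$, there are reductions with error $e^{-cn}$:

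- **(a)** from $\mathsf{Wig}_{(1+\eta)n}(\Omega)$ to $\mathsf{Cov}_n(\Omega)$, valid for all $\Omega\succeq I$;
- **(b)** from $\mathsf{Cov}_n(\Omega)$ to $\mathsf{Wig}_{(1-\eta)n}(\Omega)$, valid for all $0\prec\Omega\preceq I$.

By scaling, on the class $aI\preceq\Omega\preceq bI$ we obtain

$$\mathsf{Wig}_{(1+\eta)n/a^2}\ \longrightarrow\ \mathsf{Cov}_n\ \longrightarrow\ \mathsf{Wig}_{(1-\eta)n/b^2}.$$

Thus minimax bounds, Bayes risks, polynomial-time algorithms and hardness results transfer in both directions, for every bounded loss. This covers multi-spike models and Gaussian graphical models as well as PCA.

**Corollary 2 (spiked models).** The following hold uniformly over $|v|\in\{0,1\}$.

**(a)** Let $\eta,n,d$ be as in Theorem 1, and let $\theta>-1$. There are reductions $\mathsf{SpWig}(\lambda_+,v)\to\mathsf{SpCov}(n,\theta,v)\to\mathsf{SpWig}(\lambda_-,v)$ with error $e^{-cn}$, where

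$$\lambda_+=\frac{|\theta|\sqrt{(1+\eta)n}}{\min(1,1+\theta)},\qquad \lambda_-=\frac{|\theta|\sqrt{(1-\eta)n}}{\max(1,1+\theta)} .$$

**(b)** For all $n,d$ and $|\theta|\le\frac12$, $\mathsf{SpWig}(C|\theta|\sqrt{\max(n,d)},v)$ reduces to $\mathsf{SpCov}(n,\theta,v)$ with error $e^{-c\max(n,d)}$.

**(c)** For $n\ge d$ and $0<\theta\le\frac12$, $\mathsf{SpCov}(n,\theta,v)$ reduces to $\mathsf{SpWig}(c\theta\sqrt n,v)$ with error $e^{-cn}+2\sqrt\theta$.

In (b) and (c) the constants are absolute.

When $n\ge d$, we have $\theta\to0$ throughout the hard region. So (b) and (c) give the equivalence proposed in [2] for every $\gamma\ge1$. When $n\gg d$, part (a) gives $\lambda=(1+o(1))\theta\sqrt n$, so sharp threshold constants transfer too.

Let $\mathsf{PC}(N,K)$ be the problem of distinguishing $G(N,\frac12)$ from the same graph with a planted $K$-clique. Call a testing problem *hard* if every polynomial-time test, possibly non-uniform, has Type I plus Type II error at least $1-o(1)$. The planted clique conjecture says that $\mathsf{PC}(N,K)$ is hard whenever $K\le N^{1/2-\epsilon}$ for a fixed $\epsilon>0$.

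**Corollary 3 (hardness of sparse PCA).**

**(a)** Suppose $K\to\infty$, $K=o(\sqrt N)$, $\min(n,d)\ge3N$ and $|\theta|\le cK/\sqrt{n\log N}$. Then $\mathsf{PC}(N,K)$ reduces with error $o(1)$ to detection in $\mathsf{SpCov}(n,\theta,v)$, with $v$ uniform among unit vectors with entries in $\{0,\pm K^{-1/2}\}$.

**(b)** Let $n=\lfloor d^\gamma\rfloor$, $k=\lfloor d^\alpha\rfloor$ and $\theta=\pm d^\beta$, where $\gamma>0$, $0<\alpha<1$ and

$$\beta<\min\{\alpha-\gamma/2,\ (1-\gamma)/2,\ 0\}.$$

Under the planted clique conjecture, detection is hard over unit spikes with $\|v\|_0\le k$ and $\|v\|_\infty\le C_\alpha/\sqrt k$.

For every $\gamma\ge1$, part (b) covers the entire region below (1). Part (a) also strengthens the main theorem of [6]. Hardness of planted clique only up to $K=N^a$, with $a<\frac12$, now gives bounds tight up to logarithms for $k\lesssim\min(d,n)^a$, in place of $k\lesssim\min(d,n^{1/3})^a$.

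**Theorem 4 (sharpness).** The following hold even for Markov kernels of unbounded running time.

**(a)** In Theorem 1, neither $1+\eta$ can be replaced by a constant below 1, nor $1-\eta$ by a constant above 1.

**(b)** Suppose $n\le d$, $0<\theta\le1$, $\theta\sqrt n\to\infty$ and $\lambda=o(\theta\sqrt d)$. Then any kernel from $\mathsf{SpWig}(\lambda,v)$ to $\mathsf{SpCov}(n,\theta,v)$ has worst-case error over unit $v$ tending to 1.

So the factor $\sqrt{\max(n,d)}$ in Corollary 2(b) has the right order, and Theorem 1(a) fails for $1\ll n\ll d$. We do not settle planted-clique hardness when both $n\ll d$ and $\theta\gg1$.

### Method

As in Lou, Bresler and Pananjady [12], we start from an exact *signed* kernel and approximate it by a positive one. In both directions our kernel is built from the inverse heat flow of $\det(M)^m$. A random matrix duality [13] writes this polynomial as an average over $m$ auxiliary eigenvalues (Lemma 5). The main work is to show that almost all of the absolute mass lies in a convex region where the integrand is positive and log-concave (Proposition 6). The construction was motivated by the failure of Cramér's theorem for free convolution [14].

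## 2. The reductions

### Notation

Let $\mathbb S$ be the space of real symmetric $d\times d$ matrices, with inner product $\langle A,B\rangle=\operatorname{tr}AB$. We write $|A|$ for the Frobenius norm and $\|A\|$ for the operator norm. The GOE density is $\varphi(A)\propto e^{-|A|^2/4}$.

If the $n\ge d$ rows of $Z$ are i.i.d. $\mathcal N(0,\Theta^{-1})$, then $S=Z^\top Z$ has the Wishart density

$$w_\Theta(S)=a_{n,d}\det(\Theta)^{n/2}\det(S)^{(n-d-1)/2}e^{-\langle\Theta,S\rangle/2}\,\mathbf 1\{S\succ0\}.$$

Conversely, $Z$ has the law of $QS^{1/2}$, where $Q$ is an independent uniformly random $n\times d$ matrix with orthonormal columns. This fact was also used in [6].

For an integer $m\ge1$, put $\rho=\sqrt{2m}$. Let

$$g(h)\propto e^{-|h|^2/2}\prod_{a<b}(h_b-h_a)_+^4,\qquad h\in\mathbb R^m,$$

be the density of the ordered eigenvalues $h_1<\dots<h_m$ of the Gaussian symplectic ensemble. For $M\in\mathbb S$ with eigenvalues $\mu_j$, set

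$$\Phi(M,h)=\prod_{a=1}^m\det(M+h_aI)=\prod_{j,a}(\mu_j+h_a),\qquad \Phi_+=\Phi\cdot\mathbf 1\{M+h_1I\succ0\}.$$

### Algorithms

**Algorithm A (Wigner to samples).** Here $n=2m$. Given $Y\in\mathbb S$, draw $(M,h)$ from the density proportional to

$$\mathbf 1\{M\succ Y\}\det(M-Y)^{(n-d-1)/2}\,\varphi(M)\,\Phi_+(M,h)\,g(h). \tag{2}$$

Set $S=M-Y$ and output the rows of $s^{1/4}QS^{1/2}$.

**Algorithm B (samples to Wigner).** Here $n-d-1=2m$. Given the data matrix $X$, set $S=X^\top X/\sqrt s$. Draw $(M,h)$ from the density proportional to

$$\varphi(M-S)\,\Phi_+(M,h)\,g(h). \tag{3}$$

Output $Y=M-S$.

### Standard facts

**(F1)** [15, 16] Under $g$, the mean empirical measure of $h/\rho$ converges weakly to the semicircle law $\sigma$ on $[-2,2]$. For fixed $\delta>0$, $\mathbb P(h_1<-(2+\delta)\rho)\le C_\delta e^{-c_\delta m}$.

**(F2)** (FKG inequality [17].) Suppose a density on $\mathbb R^m$ satisfies $f(x\vee y)f(x\wedge y)\ge f(x)f(y)$. Then coordinatewise increasing functions are nonnegatively correlated under it. This applies to $g$ and its translates, since each factor $(h_b-h_a)_+$ satisfies the inequality.

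**(F3)** (Brascamp–Lieb and Bakry–Émery; see [18].) A density $e^{-V}$ on a convex set, with $\nabla^2V\succeq\tau I$, satisfies $\operatorname{Var}F\le\tau^{-1}\mathbb E|\nabla F|^2$. For 1-Lipschitz $F$ it satisfies $\mathbb P(|F-\mathbb EF|>t)\le2e^{-\tau t^2/2}$. On the unit sphere of $\mathbb R^d$, the variance bound holds with $\tau$ replaced by $\tau+d-2$, provided this is positive.

For a density on $\mathbb S$ with $\tau\ge\frac18$, a union bound over a $\frac14$-net of the sphere gives

$$\mathbb P(\|M-\mathbb EM\|>t)\le2\cdot9^de^{-t^2/64},\qquad \mathbb E\|M-\mathbb EM\|=O(\sqrt d). \tag{4}$$

In particular, (4) holds for $W$.

**(F4)** [19] For $n\ge d$, the singular values of an $n\times d$ standard Gaussian matrix lie within $\sqrt d+t$ of $\sqrt n$, except with probability $2e^{-t^2/2}$.

**(F5)** (Log-concave sampling [20].) Let $V:\mathbb R^D\to\mathbb R\cup\{\infty\}$ be convex and given by an evaluation oracle. Suppose we know $z_0$ and $B\ge2$ such that $V\le B$ within distance $1/B$ of $z_0$, and $V(z)\ge|z-z_0|-B$ everywhere. Then the density proportional to $e^{-V}$ can be sampled within total variation $\varepsilon$ in time $\mathrm{poly}(D,B,\log(1/\varepsilon))$.

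### Running time

Since $\log\det$ is concave on positive definite matrices, (2) and (3) are jointly log-concave in $(M,h)$. Let $A$ denote the given matrix, $Y$ or $S$, and take $z_0=((|A|+2)I,(1,\dots,m))$.

Within distance $\frac14$ of $z_0$, every constraint has slack at least $\frac12$, so the potential is at most $\mathrm{poly}(n,|A|)$. Globally, the potential is a quadratic with Hessian at least $\frac12I$, minus $O(n^2)$ logarithms of quantities of size $O(|z|+|A|)$. Hence (F5) applies with $B=\mathrm{poly}(n,|A|)$.

Both algorithms can therefore be implemented in polynomial time with additional error $e^{-n}$. From now on we assume exact sampling.

## 3. A mean-value identity

The next lemma is a form of the duality between the $\beta$ and $4/\beta$ ensembles due to Desrosiers [13]. We include a direct proof.

**Lemma 5.** If $W$ and $h\sim g$ are independent, then $\mathbb E\,\Phi(A+W,h)=\det(A)^m$ for all $A\in\mathbb S$.

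*Proof.* Let $F(t)=\mathbb E\,\Phi(A+\sqrt tW,\sqrt t\,h)$, so that $F(0)=\det(A)^m$. Since $\Phi$ is symmetric in $h$, we may replace $g$ by its symmetrization, which is a polynomial times a Gaussian. Integration by parts gives

$$F'(t)=\mathbb E\big[(\Delta_M+\tfrac12\mathcal L)\Phi\big](A+\sqrt tW,\sqrt t\,h),$$

where

$$\mathcal L=\sum_a\partial_{h_a}^2+4\sum_{a<b}\frac{\partial_{h_a}-\partial_{h_b}}{h_a-h_b},\qquad \Delta_M=\sum_j\partial_{\mu_j}^2+\sum_{i<j}\frac{\partial_{\mu_i}-\partial_{\mu_j}}{\mu_i-\mu_j}.$$

The second formula is the Laplacian of $\mathbb S$ acting on functions of the eigenvalues.

At a generic point put $r_{ja}=(\mu_j+h_a)^{-1}$ and

$$T_1=\sum_j\sum_{a<b}r_{ja}r_{jb},\qquad T_2=\sum_a\sum_{i<j}r_{ia}r_{ja}.$$

We have $(r_{ia}-r_{ja})/(\mu_i-\mu_j)=-r_{ia}r_{ja}$, and similarly in $h$. Therefore

$$\Delta_M\Phi=(2T_1-T_2)\Phi,\qquad \mathcal L\Phi=(2T_2-4T_1)\Phi .$$

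So the polynomial $(\Delta_M+\frac12\mathcal L)\Phi$ vanishes identically, and $F(1)=F(0)$. ∎

## 4. The signed mass is almost all positive

Let $G=\{(M,h):M\succeq2\rho I,\ M+h_1I\succ0\}$.

**Proposition 6.** For every $\eta\in(0,1)$ there are $C,c>0$ such that, if $m\ge Cd$ and $\Theta\succeq(1+\eta)\rho I$, then

$$\iint_{G^c}|\Phi(M,h)|\,\varphi(M-\Theta)\,g(h)\,dM\,dh\le e^{-cm}\det(\Theta)^m .$$

The eigenvalues of $\Theta+W$ may lie inside $[-2\rho,2\rho]$, where $\Phi$ oscillates. We show that the weight $|\Phi|$ pushes all of them out of this interval.

*Proof.* Throughout, $o(1)$ denotes a quantity that tends to 0 as $C\to\infty$ with $\eta$ fixed, uniformly in everything else. Note that $d/m\le1/C$ and $m\ge C$.

**Step 1: a smoothed logarithm.** For $z\notin[-2,2]$, let $\Gamma(z)=\int(z+y)^{-1}\sigma(dy)$. It satisfies $\Gamma+1/\Gamma=z$ and $|\Gamma|<1$. Hence

$$\operatorname{Re}\Gamma'=1-\operatorname{Re}\frac1{1-\Gamma^2}\le\frac12 .$$

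The function $q=\operatorname{Re}\Gamma$ extends to a uniformly continuous function on $\mathbb C$, with $|q|\le1$ and $q(x)=x/2$ on $[-2,2]$. In particular, $x-q(x)\le1$ for real $x\le2$.

Fix $\delta\in(0,\eta/32]$ such that $|q(z)-q(z')|\le\eta/8$ whenever $|z-z'|\le4\delta$. Let $\chi$ be a smooth radial probability density supported on $\{w\in\mathbb C:|w|\le\delta\}$. For real $x$ define

$$\ell(x)=\int_{\mathbb C}\log|x+w|\,\chi(w)\,dw,\qquad p(x)=\int\ell(x+y)\,\sigma(dy).$$

The function $\log|z|$ is subharmonic, and harmonic away from 0. So $\ell(x)\ge\log|x|$, with equality for $|x|\ge\delta$. Also, $\ell$ is smooth, and its first three derivatives are bounded by some $\kappa=\kappa(\eta)$.

By Fubini's theorem, $p'(x)=\int q(x+w)\chi(w)\,dw$. The properties of $q$ then give

$$p''\le\tfrac12\ \text{ on }\mathbb R,\qquad x-p'(x)\le1+\eta/2\ \text{ for }x\le2+4\delta. \tag{5}$$

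Define

$$U(M,h)=\sum_{j,a}\Big[\log\rho+\ell\Big(\frac{\mu_j+h_a}{\rho}\Big)\Big].$$

Then $|\Phi|\le e^U$ everywhere. For ordered $h$, we have $\Phi=e^U$ on

$$G_0=\{M\succeq(2+3\delta)\rho I,\ h_1\ge-(2+2\delta)\rho\}\subset G .$$

Let $\nu$ be the probability measure with density proportional to $e^{U}\varphi(M-\Theta)g(h)$. We will show that $\nu(G_0^c)$ is exponentially small.

**Step 2: the law of $h$ given $M$.** This law has density proportional to $g(h)\exp\sum_af(h_a)$, where $f(t)=\sum_j\ell((\mu_j+t)/\rho)$. We have

$$|f'|\le L:=\kappa d/\rho=o(1)\rho,\qquad |f''|\le\kappa d/\rho^2=o(1).$$

Let $h'\sim g$. The vector $h'\pm L\mathbf 1$ has density proportional to $g(h)e^{\pm L\sum_ah_a}$. The conditional density divided by that of $h'+L\mathbf 1$ is decreasing in $h$, and divided by that of $h'-L\mathbf 1$ it is increasing. By (F2), the conditional law of $h$ lies stochastically between those of $h'-L\mathbf 1$ and $h'+L\mathbf 1$.

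This has two consequences. First, once $L\le\delta\rho$, (F1) gives

$$\nu\big(h_1<-(2+2\delta)\rho\big)\le C_\delta e^{-c_\delta m}. \tag{6}$$

Second, each $h_a$ can be coupled with $h_a'$, by quantiles, so that $|h_a-h'_a|\le L$. Put

$$p_M(x)=\mathbb E_\nu\Big[\frac1m\sum_a\ell(x+h_a/\rho)\,\Big|\,M\Big].$$

The translates of $\ell'$ and $\ell''$ are uniformly bounded and uniformly Lipschitz. So the coupling and (F1) give

$$\sup_{M,x}\big(|p_M'(x)-p'(x)|+|p_M''(x)-p''(x)|\big)=o(1). \tag{7}$$

We also note that the conditional potential of $h$ has Hessian at least $(1-\sup|f''|)I\succeq\frac12I$ on the convex set $\{h_1<\dots<h_m\}$.

**Step 3: the law of $M$ is strongly log-concave.** The marginal density of $M$ is proportional to $e^{-V}$, where

$$V(M)=\tfrac14|M-\Theta|^2-\Psi(M),\qquad \Psi(M)=\log\int e^{U(M,h)}g(h)\,dh .$$

The first two derivatives of $U$ in $M$ are bounded, so we may differentiate under the integral. Since $m=\rho^2/2$,

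$$\nabla\Psi(M)=\frac\rho2\,p_M'(M/\rho), \tag{8}$$

where $p'_M$ acts on the eigenvalues. For $B\in\mathbb S$ with $|B|=1$,

$$\partial_B^2\Psi=\mathbb E_\nu[\partial_B^2U\mid M]+\operatorname{Var}_\nu(\partial_BU\mid M).$$

Work in an eigenbasis of $M$ and put $x_j=\mu_j/\rho$. The formula for the second derivative of a trace function, together with (5) and (7), gives

$$\mathbb E_\nu[\partial_B^2U\mid M]=\frac12\sum_{i,j}B_{ij}^2\,\frac{p_M'(x_i)-p_M'(x_j)}{x_i-x_j}\le\frac14+o(1).$$

Here the quotient is read as $p_M''(x_i)$ when $x_i=x_j$.

Next,

$$\partial_BU=\rho^{-1}\sum_{a,j}B_{jj}\,\ell'\big((\mu_j+h_a)/\rho\big).$$

Its derivative in each $h_a$ is at most $\kappa\sqrt d/\rho^2$ in absolute value. By Step 2 and (F3), its conditional variance is at most $2m\kappa^2d/\rho^4=\kappa^2d/(2m)=o(1)$.

Thus $\nabla^2V\succeq(\frac14-o(1))I\succeq\frac18I$, and (4) applies to $M$ under $\nu$.

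**Step 4: the mean of $M$.** Let $\bar M=\mathbb E_\nu M$. From $\mathbb E_\nu\nabla V=0$ and (8),

$$\bar M=\Theta+\rho\,\mathbb E_\nu\,p_M'(M/\rho). \tag{9}$$

Let $\rho x$ be the smallest eigenvalue of $\bar M$, with unit eigenvector $e$. Since $p'$ is $\kappa$-Lipschitz, the spectral theorem and Cauchy–Schwarz give

$$|e^\top p'(M/\rho)e-p'(x)|\le\kappa\,|(M/\rho-xI)e|\le\kappa\|M-\bar M\|/\rho .$$

By (4), the right side has expectation $o(1)$. Evaluating the quadratic form (9) at $e$ and using (7), we obtain

$$x\ge1+\eta+p'(x)-o(1).$$

For large $C$, (5) now forces $x>2+4\delta$. By (4) and (6),

$$\varepsilon_0:=\nu(G_0^c)\le2\cdot9^de^{-\delta^2m/32}+C_\delta e^{-c_\delta m}.$$

This is exponentially small in $m$ when $C$ is large.

**Step 5: normalization.** Let $I_0$ and $I_1$ be the integrals of $|\Phi|\,\varphi(M-\Theta)g(h)$ over $G_0$ and $G_0^c$ respectively. By Step 1,

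$$I_1\le\frac{\varepsilon_0}{1-\varepsilon_0}I_0.$$

Since $\Phi>0$ on $G_0$, Lemma 5 gives $I_0\le\det(\Theta)^m+I_1$. Therefore

$$I_1\le\frac{\varepsilon_0}{1-2\varepsilon_0}\det(\Theta)^m .$$

As $G^c\subset G_0^c$, the proposition follows. ∎

Let $P(M)$, $P_+(M)$ and $P_G(M)$ be the integrals of $\Phi$, $\Phi_+$ and $\Phi\mathbf 1_G$ against $g(h)\,dh$. Lemma 5 says that

$$\int\varphi(M-A)P(M)\,dM=\det(A)^m\qquad\text{for all }A\in\mathbb S. \tag{10}$$

Under the hypotheses of Proposition 6,

$$\int\varphi(M-\Theta)\,|P(M)-P_*(M)|\,dM\le e^{-cm}\det(\Theta)^m\qquad\text{for }P_*\in\{P_+,P_G\}. \tag{11}$$

## 5. Proof of Theorem 1

Put $\Theta=\sqrt s\,\Omega$. We write $\varepsilon=e^{-cn}$, decreasing $c$ and increasing $C$ as needed.

We will use one elementary inequality. If $\int f=1$, and $\tilde f\ge0$ has finite positive integral, then

$$\Big\|\frac{\tilde f}{\int\tilde f}-f\Big\|_1\le\Big|1-\int\tilde f\Big|+\|\tilde f-f\|_1\le2\|\tilde f-f\|_1. \tag{12}$$

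### Part (a)

Here $s=(1+\eta)n$. If $n$ is odd, generate $n+1$ samples and discard one. So we may run Algorithm A with $n=2m$, and for large $C$ we have $\Theta\succeq(1+\eta/3)\rho I$.

Define the signed kernel

$$T(Y,S)=a_{n,d}\det(S)^{(n-d-1)/2}\,\mathbf 1\{S\succ0\}\,\frac{\varphi(Y+S)}{\varphi(Y)}\,P(Y+S).$$

Define $T_+$ in the same way, with $P_+$ in place of $P$. Algorithm A draws $S$ from the normalization $\bar T(Y,\cdot)$ of $T_+(Y,\cdot)$.

Let $\psi(M)=\varphi(M-\Theta)P(M)/\det(\Theta)^m$, which has integral 1 by (10). Expanding the squares gives

$$\varphi(Y-\Theta)\,T(Y,S)=w_\Theta(S)\,\psi(Y+S). \tag{13}$$

So the $S$-marginal of the signed density (13) is exactly $w_\Theta$.

We claim that $\int T(Y,S)\,dS=1$ for almost every $Y$. For $B\in\mathbb S$ near 0, identity (10) and the Wishart normalization give

$$\int e^{\langle B,M\rangle/2}\psi(M)\,dM=e^{\langle B,\Theta\rangle/2+|B|^2/4}\,\frac{\det(\Theta+B)^m}{\det(\Theta)^m},$$

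$$\int e^{-\langle B,S\rangle/2}w_\Theta(S)\,dS=\frac{\det(\Theta)^m}{\det(\Theta+B)^m}.$$

Both integrals converge absolutely, and the determinants cancel in their product. Since $Y=M-S$, the $Y$-marginal of (13) has the same Laplace transform near 0 as $\varphi(\cdot-\Theta)$. The two therefore agree, which proves the claim.

Now (12), (13) and (11) give

$$\iint\varphi(Y-\Theta)\,|\bar T-T|\,dS\,dY\le\frac{2}{\det(\Theta)^m}\int\varphi(M-\Theta)\,|P_+-P|\,dM\le2\varepsilon .$$

Hence the law of $S$ is within $\varepsilon$ of $w_\Theta$. The output is therefore within $\varepsilon$ of $\mathcal N(0,\sqrt s\,\Theta^{-1})^{\otimes n}=\mathsf{Cov}_n(\Omega)$. ∎

### Part (b)

Here $s=(1-\eta)n$. Discard one sample if necessary, so that $n-d-1=2m$. The matrix $S=X^\top X/\sqrt s$ has density $w_\Theta$. For large $C$ we have $\Theta\preceq(1-\eta/3)\rho I$. Define

$$\mathcal A=\{S\succeq(1+\eta/4)\rho I\},\qquad \mathcal B=\{Y\preceq(1-\eta/4)\rho I\}.$$

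Since $\Omega^{-1}\succeq I$, (F4) gives $X^\top X\succeq(1-\eta/8)nI$, and hence $S\in\mathcal A$, with probability at least $1-\varepsilon$. By (4), $\Theta+W\in\mathcal B$ with probability at least $1-\varepsilon$.

Define

$$R(S,Y)=\varphi(Y)P(S+Y)/\det(S)^m,$$

and define $R_+$ and $R_G$ with $P_+$ and $P_G$ in place of $P$. By (10), $\int R(S,Y)\,dY=1$. Algorithm B draws $Y$ from the normalization $\bar R(S,\cdot)$ of $R_+(S,\cdot)$.

For $S\in\mathcal A$, apply (11) with $S$ in the role of $\Theta$. Together with (12), this gives $\|\bar R(S,\cdot)-R_G(S,\cdot)\|_1\le3\varepsilon$. The density of the output is therefore within $4\varepsilon$ in $L^1$ of

$$j(Y)=\int_{\mathcal A}w_\Theta(S)R_G(S,Y)\,dS .$$

The factors $\det(S)^m$ cancel in this integral. Substituting $M=S+Y$ and completing the square, we get

$$j(Y)=\varphi(Y-\Theta)\int\mathbf 1\{M-Y\in\mathcal A\}\,\omega(M)\,dM,$$

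where

$$\omega(M)=a_{n,d}\det(\Theta)^{n/2}e^{|\Theta|^2/4-\langle\Theta,M\rangle/2}P_G(M)\ge0 .$$

The function $\omega$ vanishes unless $M\succeq2\rho I$. For such $M$, and for $Y\in\mathcal B$, we always have $M-Y\in\mathcal A$. Writing $J=\int\omega$, we conclude that

$$J\,\varphi(Y-\Theta)\mathbf 1_{\mathcal B}(Y)\le j(Y)\le J\,\varphi(Y-\Theta).$$

Integrating, and using $|\int j-1|\le4\varepsilon$, gives

$$1-4\varepsilon\le J\le\frac{1+4\varepsilon}{1-\varepsilon}.$$

Thus $\|j-\varphi(\cdot-\Theta)\|_1\le J\varepsilon+|J-1|=O(\varepsilon)$. The output is within $O(\varepsilon)$ of $\mathsf{Wig}_s(\Omega)$. ∎

## 6. Proofs of the corollaries

The signal in a spiked Wigner matrix can be multiplied by any $t\in[0,1]$ without error: replace $Y$ by $tY+\sqrt{1-t^2}\,W'$, with $W'$ an independent GOE matrix. We use this freely.

**Proof of Corollary 2.**

(a) For $r>0$ let

$$\Omega_r=r(I+\theta vv^\top)^{-1}=rI-\frac{r\theta}{1+\theta}vv^\top .$$

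Then $\mathsf{Cov}_n(\Omega_r)$ is a rescaling of $\mathsf{SpCov}(n,\theta,v)$. After subtracting $r\sqrt s\,I$ and possibly changing sign, $\mathsf{Wig}_s(\Omega_r)$ becomes $\mathsf{SpWig}(r|\theta|\sqrt s/(1+\theta),v)$.

For $r=\max(1,1+\theta)$ we have $\Omega_r\succeq I$, and Theorem 1(a) applies. For $r=\min(1,1+\theta)$ we have $\Omega_r\preceq I$, and Theorem 1(b) applies.

(b) Let $C_0$ be an integer at least as large as the constant $C$ of Theorem 1 for $\eta=\frac12$. Use (a) to generate $C_0\max(n,d)$ samples, and keep $n$ of them.

(c) Write the data as $\sqrt\theta\,\xi v^\top+Z$, where $\xi\in\mathbb R^n$ and $Z$ are independent and standard Gaussian. Append standard Gaussian rows to reach $n'=C_0n$ rows, and multiply on the left by a Haar orthogonal matrix. The result is

$$\sqrt\theta\,|\xi|\,\zeta v^\top+Z',$$

where $\zeta$ is uniform on the unit sphere of $\mathbb R^{n'}$, $Z'$ is standard Gaussian, and $|\xi|,\zeta,Z'$ are independent.

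The model $\mathsf{SpCov}(n',\theta/C_0,v)$ has the same form, with $|\xi|$ replaced by $|\xi'|/\sqrt{C_0}$ for $\xi'\sim\mathcal N(0,I_{n'})$. Both scalars are within $\sqrt2$ of $\sqrt n$ in $L^1$. Shifting a standard Gaussian by a vector of length $t$ changes its law by at most $t/\sqrt{2\pi}$ in total variation. So the two laws are within $2\sqrt\theta$. Now apply (a). ∎

**Proof of Corollary 3.** We use the following known reduction ([6, Section 4], building on [21]). Suppose $K\to\infty$ and $K=o(\sqrt N)$. Then $\mathsf{PC}(N,K)$ reduces with error $o(1)$ to distinguishing a $3N\times3N$ standard Gaussian matrix $Z$ from $Z+\mu\mathbf 1_H\mathbf 1_H^\top$. Here $H$ is a uniform $K$-subset and $\mu=c'/\sqrt{\log N}$ for an absolute constant $c'>0$.

(a) The map $A\mapsto(A+A^\top)/\sqrt2$ turns this into $\mathsf{SpWig}(\sqrt2\mu K,v)$ in dimension $3N$, with $v=0$ or $v=\mathbf 1_H/\sqrt K$. Apply Corollary 2(b). Then append $d-3N$ independent standard Gaussian coordinates to each sample, and apply one uniformly random signed permutation to the coordinates.

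(b) Choose $a$ with

$$\max(0,\beta+\gamma/2)<a<\min(\alpha,\tfrac12,\tfrac\gamma2).$$

Put $K=\lfloor d^a\rfloor$ and $N=\lfloor\min(n,d)/6\rfloor$. Then $K\le N^{1/2-\epsilon}$ for some fixed $\epsilon>0$, and $|\theta|=o(K/\sqrt{n\log N})$.

Let $b$ be the largest power of 2 with $bK\le k$, and put $d'=b\lfloor d/b\rfloor\ge d/2$. Apply (a) in dimension $d'$. We then spread the spike, much as in the reflection cloning of [5]. Rotate each sample by a block-diagonal orthogonal matrix whose blocks are normalized $b\times b$ Hadamard matrices, and pad with noise to dimension $d$. This preserves the null distribution.

The new spike is a unit vector with at most $bK\le k$ nonzero entries. Fix an integer $t>1/(1-\alpha)$. The probability that some block contains $t$ or more points of the old support is at most $d(bK/d')^t\le d(2k/d)^t=o(1)$. Otherwise, every entry of the new spike has absolute value at most $t/\sqrt{bK}\le t\sqrt{2/k}$.

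A test for the stated class of spikes thus gives a test for $\mathsf{PC}(N,K)$ whose error is larger by at most $o(1)$. ∎

## 7. Proof of Theorem 4

(a) Compare $\Omega=I$ with $\Omega=I\pm n^{-1/2}e_1e_1^\top$, choosing the sign to stay in the relevant class. Let $F$ be the standard normal distribution function.

In $\mathsf{Wig}_{\tau n}$, the two laws are at total variation distance $2F(\sqrt{\tau/8})-1$. In $\mathsf{Cov}_n$, the central limit theorem for the log-likelihood ratio shows that the distance tends to $2F(\sqrt{1/8})-1$.

Markov kernels do not increase total variation. So vanishing error requires $\tau\ge1$ in Theorem 1(a), and $\tau\le1$ in Theorem 1(b).

(b) Draw $v$ uniformly from the unit sphere. Consider the event

$$E=\big\{\|X\|\le3\sqrt d,\quad |X|\le\sqrt d(\sqrt n+1),\quad |Xv|\ge(1+\theta/4)\sqrt n\big\}.$$

Suppose first that $X\sim\mathsf{SpCov}(n,\theta,v)$. Then $|X|=\sqrt{nd}+O_{\mathbb P}(1)$ and $|Xv|=\sqrt{(1+\theta)n}+O_{\mathbb P}(1)$. Together with (F4), applied to the transpose, this gives $\mathbb P(E)\to1$.

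Suppose instead that $X$ is produced by a kernel from $Y\sim\mathsf{SpWig}(\lambda,v)$. Given $(X,Y)$, the vector $v$ has density proportional to $\exp(\lambda v^\top Yv/2)$ on the sphere.

With probability tending to 1, $\|Y\|=O(\sqrt d)$. The spherical Hessian of the exponent then has norm at most $2\lambda\|Y\|=o(\theta d)$. By (F3), the conditional law satisfies $\operatorname{Var}f\le D^{-1}\mathbb E|\nabla f|^2$, with

$$D=d-2-o(\theta d)=d(1-o(\theta)).$$

This law is symmetric under $v\mapsto-v$, so it has mean zero. Apply the variance bound to each coordinate of $Xv$, and also to $|Xv|$. If $X$ satisfies the first two conditions of $E$, we obtain

$$\mathbb E\big[\,|Xv|\ \big|\ X,Y\big]\le\frac{|X|}{\sqrt D}\le\sqrt n+o(\theta\sqrt n),\qquad \operatorname{Var}\big(|Xv|\ \big|\ X,Y\big)\le\frac{\|X\|^2}{D}=O(1).$$

Since $\theta\sqrt n\to\infty$, Chebyshev's inequality gives $\mathbb P(E)\to0$.

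The two joint laws of $(v,X)$ are therefore at total variation distance tending to 1. The worst-case error of the kernel is at least this distance. ∎
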